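\documentclass[10pt]{amsart}
\usepackage[margin=3.1cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\dv}{div}

\title[A fractional Michael--Simon inequality for every order and every norm]
{A fractional Michael--Simon inequality\\ for every order and every norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $s\in(0,1)$ and every norm on $\R^n$, we prove that the total
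absolute fractional mean curvature of a set controls its $s$-perimeter, and
also a fractional perimeter of higher order. No convexity, stability or
smoothness is assumed. This follows from an estimate for nonlocal energies of
order $s$: a bound on the inner variation alone gives higher integrability of
the energy density. We characterize the homogeneous Lipschitz kernels for which
this estimate holds. Without any monotonicity formula, we deduce density
estimates and strong compactness for stationary points of anisotropic
fractional perimeters, and the strong convergence to such points of
bounded-energy solutions of anisotropic nonlocal Allen--Cahn equations.
\end{abstract}
\maketitle

\section{Introduction}
For a smooth bounded set $E\subset\R^n$, $n\ge3$, the Sobolev inequality of
Allard~\cite{All72} and Michael and Simon~\cite{MS73}, applied to a constant
function, bounds the perimeter by the mass of its first variation:
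\begin{equation*}\tag{MS}\label{MS}
 P(E)^{\frac{n-2}{n-1}}\le C\int_{\partial E}|H|\dd\HH^{n-1}.
\end{equation*}
For anisotropic perimeters there is no monotonicity formula, and the analogue
of \eqref{MS} is very recent. After work of De Philippis and
Pigati~\cite{DP26}, it was proved by Firester and Tsiamis~\cite{FT26} and, for
a wider class of integrands, by De Philippis, Gennaioli, Pigati and
Rindler~\cite{DGPR26}. Both proofs build on Gennaioli and Rindler~\cite{GR26}.

\smallskip
This paper deals with nonlocal perimeters. Throughout, $n\ge2$, $0<s<1$, and
\[
 K(z)=a(z/|z|)\,|z|^{-n-s},\qquad
 a:\mathbb S^{n-1}\to(0,\infty)\ \text{ even and Lipschitz}.
\]
The perimeter and the mean curvature associated with $K$ are
\[
 P_K(E)=\int_E\int_{\R^n\setminus E}K(x-y)\dd y\dd x,\qquad
 H_K^E(x)={\rm p.v.}\int_{\R^n}(\chi_{\R^n\setminus E}-\chi_E)(y)K(x-y)\dd y.
\]
For $a\equiv1$ these are the fractional perimeter $P_s$ and the curvature
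$H_s^E$ of~\cite{CRS10}. The kernels $K(z)=\|z\|^{-n-s}$, where $\|\cdot\|$ is
any norm, give the anisotropic fractional perimeters of Ludwig~\cite{Lud14}.

Cabr\'e, Cozzi and Csat\'o~\cite{CCC23} proved that convex sets satisfy
\begin{equation}\label{area}
 P(E)^{\frac{n-1-s}{n-1}}\le C\int_{\partial E}|H_s^E|\dd\HH^{n-1},
\end{equation}
and asked whether convexity is needed. Julin and Palatucci~\cite{JP26} showed
that \eqref{area} is false for general sets when $s<(n-1)/n$. It is then
natural to ask what a bound on the fractional mean curvature does control, and
whether it still gives the compactness for which \eqref{MS} is used.

\smallskip
In \eqref{area}, unlike \eqref{MS}, the right-hand side is not the first
variation of the functional on the left. We show that, once the two are
matched, the inequality holds for every order and every norm:
\begin{equation*}\tag{${\rm MS}_K$}\label{MSK}
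 P_K(E)^{\frac{n-1-s}{n-s}}\le C\int_{\partial E}|H_K^E|\dd\HH^{n-1}.
\end{equation*}
In fact the right-hand side controls $P_\sigma(E)$ for some $\sigma>s$
(Theorem~\ref{thm_sets}). This comes from an estimate for arbitrary maps
(Theorem~\ref{thm_maps}), which holds if and only if the symbol of $K$
satisfies the algebraic condition \eqref{A} below. The condition is a nonlocal
version of the rank part of the atomic condition of~\cite{DDG18}. Norms satisfy
it by a convexity theorem of Berck~\cite{Ber09}.

The gain of differentiability can be localized, and it gives compactness
(Theorems~\ref{thm_reg} and~\ref{thm_AC}). No energy is lost along sequences of
sets with bounded $K$-perimeter and bounded first variation, or along
bounded-energy solutions of the Allen--Cahn equation with kernel $K$. In
particular, limits of critical points are stationary.

For the Euclidean kernel, this compactness of critical points is a theorem of
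Millot, Sire and Wang~\cite{MSW19}, who also show that stationary boundaries
have dimension $n-1$. Their proof rests on the Caffarelli--Silvestre extension
and a monotonicity formula, which are not available for general $K$; the same
restriction appears in~\cite[Section~5]{CCS21}. For general kernels, perimeter
estimates were proved for \emph{stable} sets by Cinti, Serra and
Valdinoci~\cite{CSV19}, and volume density estimates, by a pointwise argument
on the curvature, by Kwa\'snicki and Thompson~\cite{KT26}. Here we use only the
weak first variation.

\smallskip
To prove the estimate, we write the first variation as the divergence of an
integrable stress, by spreading each interaction along a segment as in
Noll~\cite{Nol55}. At frequency $\xi$ the Euclidean stress is proportional to
$I-s\,\xi\otimes\xi/|\xi|^2$. This matrix is invertible for $s<1$, whereas the
stress of a classical hypersurface is not. We then smooth the stress at all
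scales, and bound the gradient of its size by the gradient of its direction.
This idea is the basis of the heat flow arguments in~\cite{GR26,DGPR26}, and
higher integrability for fields with values in a convex set of invertible
matrices is contained in~\cite{DGPR26}. That result does not apply here,
because only the high-frequency part of our stress is invertible, and only on
average. The main point of the proof is to replace the low-frequency part, at
each scale, by a multiple of the identity, and to show that the resulting
errors are summable over all scales.

We do not determine the best $\sigma$, our constants are not uniform as
$s\to1$, and we obtain no bound on the classical perimeter. By the example
of~\cite{JP26}, $\sigma$ cannot exceed $ns/(n-1)$ in the Euclidean case; see
Remark~\ref{rem}.

\medskip
\section{The inequality}

The letters $c$ and $C$ denote positive constants determined by $n$, $s$ and
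$K$. Maps take values in a separable real Hilbert space, on which the constants
do not depend. We write $d_zu(x)=u(x+z)-u(x)$ and
\[
 e_u(x)=\int_{\R^n}|d_zu(x)|^2K(z)\dd z,\qquad
 \EE(u)=\frac12\int_{\R^n}e_u\dd x,
\]
so that $\EE(\chi_E)=P_K(E)$. The first variation of $\EE$ along the flow of
$X\in C^1_c(\R^n;\R^n)$ is
\begin{equation}\label{first}
\begin{split}
 \delta\EE(u)[X]=\frac12\iint|u(x)-u(y)|^2\Big[&(\dv X(x)+\dv X(y))K(x-y)\\
 &+\nabla K(x-y)\cdot(X(x)-X(y))\Big]\dd x\dd y.
\end{split}
\end{equation}
Its mass $\|\delta\EE(u)\|(\Omega)$ in an open set $\Omega$ is the supremum of
\eqref{first} over $X\in C^1_c(\Omega;\R^n)$ with $|X|\le1$. We omit $\Omega$
when it is $\R^n$, and we put $\delta P_K(E)=\delta\EE(\chi_E)$. If $E$ is
bounded and of class $C^2$, then cutting off $K$ near the origin and using the
divergence theorem gives
$\delta P_K(E)[X]=\int_{\partial E}H_K^E\,X\cdot\nu_E\dd\HH^{n-1}$. For such
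sets, $\|\delta P_K(E)\|=\int_{\partial E}|H_K^E|\dd\HH^{n-1}$.

The symbol
\[
 m(\xi)=\int_{\R^n}(1-\cos\xi\cdot z)K(z)\dd z
 =c_s\int_{\mathbb S^{n-1}}|\xi\cdot\theta|^sa(\theta)\dd\theta
\]
is $s$-homogeneous, and it is positive and $C^1$ away from the origin. Set
\[
 \Sigma(\xi)=I-\frac{\xi\otimes\nabla m(\xi)}{m(\xi)},\qquad
 \KK=\operatorname{conv}\{\Sigma(\xi):|\xi|=1\}.
\]
The set $\KK$ is compact. Our condition on the kernel is:
\begin{equation*}\tag{A}\label{A}
 \text{every matrix in $\KK$ is invertible.}
\end{equation*}

\begin{theorem}\label{thm_sets}
Let $K(z)=\|z\|^{-n-s}$ for some norm or, more generally, let $K$
satisfy~\eqref{A}. There is $\sigma\in(s,1)$ such that every measurable set $E$
with $|E|+P_K(E)<\infty$ satisfies
\begin{equation}\label{main_sets}
 P_K(E)^{\frac{n-1-s}{n-s}}+P_\sigma(E)^{\frac{n-1-s}{n-\sigma}}
 \le C\,\|\delta P_K(E)\|.
\end{equation}
In particular, \eqref{MSK} holds for all bounded sets of class $C^2$.
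\end{theorem}

\begin{theorem}\label{thm_maps}
The kernel $K$ satisfies \eqref{A} if and only if there are
$p\in(1,\frac n{n-1})$ and $C$ such that
\begin{equation}\label{main_maps}
 \|e_u\|_{L^p}\le C\,\EE(u)^{1-\vartheta}\,\|\delta\EE(u)\|^{\vartheta},
 \qquad\vartheta=n\Big(1-\frac1p\Big),
\end{equation}
for all Hilbert-valued maps $u\in L^2(\R^n)$ with $\EE(u)<\infty$.
\end{theorem}

We first introduce the stress. Let
$\ell(x,z)=\int_0^1|d_zu(x-\theta z)|^2\dd\theta$ and
\begin{equation}\label{stress}
 T(x,z)=|d_zu(x)|^2K(z)\,I+\tfrac12\,\ell(x,z)\,\nabla K(z)\otimes z,
 \qquad T_u(x)=\int_{\R^n}T(x,z)\dd z.
\end{equation}
Since $|z||\nabla K(z)|\le CK(z)$, we have $\|T_u\|_{L^1}\le C\EE(u)$.
Inserting $d_zX(y)=\int_0^1DX(y+\theta z)z\dd\theta$ in \eqref{first} gives
\[
 \delta\EE(u)[X]=\int_{\R^n}T_u:DX\dd x.
\]
Thus $\|\delta\EE(u)\|$ is the mass of $\dv T_u$, the divergence being taken
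along rows.

\begin{lemma}\label{lem_symbol}
{\rm(i)} If $v\in L^2$ and $\EE(v)<\infty$, then $\int T_v\dd x=\EE(v)M$ for
some $M\in\KK$.

{\rm(ii)} The matrix $(1-\frac sn)I$ belongs to $\KK$. Consequently, if
\eqref{A} holds, then
\begin{equation}\label{elliptic}
 |(\alpha M+\beta I)w|\ge c(\alpha+\beta)|w|
 \qquad\text{for all }M\in\KK,\ \alpha,\beta\ge0,\ w\in\R^n.
\end{equation}

{\rm(iii)} For every norm, the kernel $\|z\|^{-n-s}$ satisfies \eqref{A}.
\end{lemma}
\begin{proof}
For an invertible matrix $L$ one has
$\int(1-\cos\xi\cdot z)K(Lz)\dd z=|\det L|^{-1}m(L^{-T}\xi)$. Differentiating
at $L=I$, we find
\begin{equation}\label{fourier}
 \int_{\R^n}2(1-\cos\xi\cdot z)\Big(K(z)I+\tfrac12\nabla K(z)\otimes z\Big)\dd z
 =m(\xi)\Sigma(\xi).
\end{equation}
By Plancherel's theorem, $\int T_v\dd x=\int m\Sigma|\hat v|^2\dd\xi$ and
$\EE(v)=\int m|\hat v|^2\dd\xi$. This proves~(i).

An integration by parts gives
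$\int\xi\otimes\nabla m\,e^{-m}\dd\xi=I\int e^{-m}\dd\xi$, and taking traces
gives $s\int me^{-m}=n\int e^{-m}$. So the average of $\Sigma$ with weight
$me^{-m}$ is $(1-\frac sn)I$. It follows that $\alpha M+\beta I$ is an element
of $\KK$ multiplied by a factor at least $\alpha+\beta$. Since $\KK$ is
compact, (ii) follows.

Berck's theorem~\cite{Ber09} states that, for an origin-symmetric convex body
$D$ and $\gamma>-1$, $\gamma\ne0$, the function
$\xi\mapsto(\int_D|\xi\cdot x|^\gamma\dd x)^{1/\gamma}$ is a norm. If
$K=\|\cdot\|^{-n-s}$ and $D$ is the unit ball of $\|\cdot\|$, polar coordinates
give $m(\xi)=c\int_D|\xi\cdot x|^s\dd x$. Hence $N=m^{1/s}$ is a norm, and
\[
 N\big(w-\Sigma(\xi)w\big)=s\,|\nabla N(\xi)\cdot w|\le sN(w).
\]
By convexity, $N(w-Mw)\le sN(w)$ for all $M\in\KK$. As $s<1$, $M$ is injective.
\end{proof}

We need smoothing operators whose kernel has a bounded logarithmic derivative,
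which the Gaussian does not. For $t>0$ let
\[
 J_t=(1-t\Delta)^{-1},\qquad Q_t=e^{t\Delta}J_t,\qquad
 \mathcal L_t=\Delta+t^{-1}(J_t-1).
\]
Taking Fourier transforms shows that $\partial_tQ_t=\mathcal L_tQ_t$. If
$g_\tau$ is the heat kernel, then $J_1$ and $Q_1$ are the convolutions with the
radially decreasing probability densities
\[
 j=\int_0^\infty e^{-\tau}g_\tau\dd\tau,\qquad
 q=\int_1^\infty e^{1-\tau}g_\tau\dd\tau,
\]
which have finite moments of all orders. The kernels $j_t,q_t$ of $J_t,Q_t$ are
their dilations by $\sqrt t$. \emph{In the rest of this section $r$ stands for
$\sqrt t$.}

\begin{lemma}\label{lem_Q}
We have
\begin{equation}\label{q}
 q(x)\le Ce^{-|x|/2},\qquad |\nabla q|+|D^2q|\le Cq.
\end{equation}
Let $1<p\le2$, let $\phi\in L^p$ be nonnegative and not zero, and put
$\phi_t=Q_t\phi$. Then
$\mathcal I(\phi)=\int_0^1\int\phi_t^{p-2}|\nabla\phi_t|^2\dd x\dd t$ satisfies
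\begin{equation}\label{dissipation}
 (p-1)\,\mathcal I(\phi)\le\|\phi\|_{L^p}^p-\|\phi_1\|_{L^p}^p
 \le C(p-1)\,\mathcal I(\phi),
\end{equation}
with $C$ independent of $p$.
\end{lemma}
\begin{proof}
The first bound in \eqref{q} follows from
$\frac\tau4+\frac{|x|^2}{4\tau}\ge\frac{|x|}2$. The range
$1\le\tau-\frac{|x|}2\le2$ shows that $q(x)\ge c(1+|x|)^{-n/2}e^{-|x|}$. For
$\tau\ge1$, the quantity $|\nabla g_\tau|+|D^2g_\tau|$ is at most $Cg_\tau$ if
$\tau\ge|x|/8$, and at most $C|x|^2e^{-2|x|}$ otherwise. This gives the second
bound.

Next,
\[
 -\frac{\rm d}{{\rm d}t}\int\phi_t^p
 =p(p-1)\int\phi_t^{p-2}|\nabla\phi_t|^2
 +\frac p{2t}\iint j_t(h)\,d_h(\phi_t^{p-1})\,d_h\phi_t\dd x\dd h.
\]
The last term is nonnegative, which gives the lower bound in
\eqref{dissipation}. If $\alpha>0$ and $\beta=e^{-\lambda}\alpha$ with
$\lambda\ge0$, then
\[
 (\alpha^{p-1}-\beta^{p-1})(\alpha-\beta)
 \le(p-1)\alpha^p\lambda\min\{\lambda,1\}
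 \le C(p-1)(1+\lambda)(\alpha^{p/2}-\beta^{p/2})^2.
\]
By \eqref{q}, $|d_h\log\phi_t|\le C|h|/r$. So the last term is at most
\[
 C(p-1)\int j_t(h)\Big(1+\frac{|h|}r\Big)\frac{|h|^2}{r^2}\dd h
 \int|\nabla\phi_t^{p/2}|^2\dd x,
\]
which gives the upper bound.
\end{proof}

The following is our main estimate. The terms $W$ and $G$ will be needed in
Section~\ref{sec_comp}.

\begin{proposition}\label{prop}
Assume \eqref{A}. There is $p=p(n,s,K)\in(1,1+\frac1{2n}]$, with $sp<1$, for
which the following holds. Let $u\in L^2$ with $\EE(u)<\infty$, let
$0\le W\in L^1$, and suppose that
\[
 \dv(T_u+WI)=F+\dv G\qquad\text{in }\R^n,
\]
where $F$ is a finite measure and $G\in L^1\cap L^p$. Then
\[
 \|e_u+W\|_{L^p}\le C\big(\EE(u)+\|W\|_{L^1}+|F|(\R^n)
 +\|G\|_{L^1}+\|G\|_{L^p}\big).
\]
\end{proposition}
\begin{proof}
Let $1<p\le1+\frac1{2n}$. We choose $p$ at the end, and until then all
constants are independent of it.

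\smallskip
\noindent\textit{Step 1: Reductions and notation.}
Replacing $W$ by $W+|G|$ and $G$ by $G+|G|I$, we may assume that $|G|\le CW$.
Set
\[
 f(x,z)=\big(|d_zu(x)|^2+\ell(x,z)\big)K(z),\qquad
 f(x)=W(x)+\int f(x,z)\dd z.
\]
Then $|T(x,z)|\le Cf(x,z)$, $e_u+W\le f$ and
$\|f\|_{L^1}=4\EE(u)+\|W\|_{L^1}$. We shall bound $\|f\|_{L^p}$, and we may
suppose that $f\not\equiv0$.

We may also assume that $f$ is bounded. Indeed, let $\gamma$ be a standard
mollifier and consider $\tilde u(x)=u(x-\cdot)$, a map with values in the
Hilbert space $L^2(\gamma\dd h)$. Since
$|d_z\tilde u|^2=\gamma*|d_zu|^2$, we have $T_{\tilde u}=\gamma*T_u$ and
$e_{\tilde u}=\gamma*e_u$. So the hypotheses hold for $\tilde u$, $\gamma*W$,
$\gamma*F$, $\gamma*G$, and the general case follows by Fatou's lemma.

Let $\MM$ be the Hardy--Littlewood maximal operator, $\omega=(\MM f)^{p-1}$ and
$f_t=Q_tf$. Then $f_t^{p-1}\le\omega$, and by the maximal theorem
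\begin{equation}\label{weight}
 \int\omega f\le\Big(\frac C{p-1}\Big)^{p-1}\|f\|_{L^p}^p\le C\|f\|_{L^p}^p.
\end{equation}
Coifman and Rochberg~\cite{CR80} proved that
$\MM((\MM f)^{1/2})\le C(\MM f)^{1/2}$. By Jensen's inequality,
$\MM\omega\le C\omega$ uniformly in $p$. Hence
\begin{equation}\label{A1}
 \int\omega\,(k*\phi)\le C\|k\|_{L^1}\int\omega\phi
 \qquad\text{if $\phi\ge0$ and $k\ge0$ is radially nonincreasing.}
\end{equation}

We now replace the stress of the interactions longer than $r$ by a multiple of
the identity:
\[
 R_r(x)=\int_{|z|>r}\big(f(x,z)I-T(x,z)\big)\dd z,\qquad
 S_t=Q_t(T_u+WI+R_r),\qquad A_t=\frac{S_t}{f_t}.
\]
Note that $|A_t|\le C$ and, by \eqref{q}, $|\nabla f_t|\le Cf_t/r$. For fixed
$t$, the first two spatial derivatives of $f_t$ and $S_t$ are bounded by a
multiple of $f_t$. This justifies the integrations by parts below.

\smallskip
\noindent\textit{Step 2: Estimate on the direction.}
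We claim that
\begin{equation}\label{direction}
 \int_0^1\!\!\int f_t^p|\nabla A_t|^2\dd x\dd t\le C\|f\|_{L^p}^p.
\end{equation}
For $\phi>0$ and a matrix $S$, let $\Psi(\phi,S)=\phi^{p-2}|S|^2$. Given a
direction $(\dot\phi,\dot S)$, put $A=S/\phi$, $b=\dot\phi/\phi$ and
$\dot A=\dot S/\phi-bA$. The second derivative of $\Psi$ in that direction is
\[
 \phi^p\Big(2|\dot A|^2+4(p-1)\,b\,A:\dot A+p(p-1)b^2|A|^2\Big)
 \ge\phi^p|\dot A|^2,
\]
because $p\le4/3$. In particular, $\Psi$ is convex. For $U=(f_t,S_t)$, Jensen's
inequality therefore gives
$\int D\Psi(U)\cdot(J_tU-U)\le\int(\Psi(J_tU)-\Psi(U))\le0$. Since
\[
 (\partial_t-\mathcal L_t)f_t=0,\qquad
 (\partial_t-\mathcal L_t)S_t=Q_t(\partial_tR_{\sqrt t}),
\]
and $|\partial_S\Psi(U)|\le Cf_t^{p-1}\le C\omega$, we obtain from \eqref{A1}
\[
 \frac{\rm d}{{\rm d}t}\int\Psi(f_t,S_t)+\int f_t^p|\nabla A_t|^2
 \le C\int\omega\,|\partial_tR_{\sqrt t}|.
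\]
We have $0\le\int\Psi(f_t,S_t)\le C\|f\|^p_{L^p}$ and, by polar coordinates,
$\int_0^1|\partial_tR_{\sqrt t}|\dd t\le Cf$. Integrating in $t$ and using
\eqref{weight} proves \eqref{direction}.

\smallskip
\noindent\textit{Step 3: Ellipticity up to an error.}
Fix $x$ and $t$, and set
\[
 \varphi(y)=q_t(x-y)^{1/2},\qquad v=\varphi\,\big(u-Q_tu(x)\big),\qquad
 V_t(x)=\|v\|_{L^2}^2.
\]
For $|z|\le r$ and $0\le\theta\le1$ we have
\[
 \varphi(y+\theta z)\,d_zu(y)
 =\frac{\varphi(y+\theta z)}{\varphi(y+z)}\,v(y+z)
 -\frac{\varphi(y+\theta z)}{\varphi(y)}\,v(y).
\]
Both quotients are $1+O(|z|/r)$ by \eqref{q}. Therefore
\[
 \Big|\int q_t(x-y)|d_zu(y-\theta z)|^2\dd y-\|d_zv\|_{L^2}^2\Big|
 \le C\,\frac{|z|}r\,V_t(x).
\]
For $|z|>r$ we simply use $\|d_zv\|_{L^2}^2\le4V_t(x)$. Since $s<1$, the
integral of $\min\{|z|/r,1\}K(z)$ is $Cr^{-s}$. It follows that
$\EE(v)<\infty$ and
\[
 \Big|S_t(x)-\int T_v\dd y-\beta I\Big|+\big|f_t(x)-4\EE(v)-\beta\big|
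 \le Cr^{-s}V_t(x),
\]
where $\beta=Q_t\big(W+\int_{|z|>r}f(\cdot,z)\dd z\big)(x)\ge0$. By
Lemma~\ref{lem_symbol}(i) and \eqref{elliptic},
\begin{equation}\label{garding}
 f_t\,|w|\le C|S_tw|+Cr^{-s}V_t\,|w|\qquad\text{for all }w\in\R^n.
\end{equation}

\smallskip
\noindent\textit{Step 4: Summing the errors.}
We claim that
\begin{equation}\label{errors}
 \int_0^1\!\!\int\omega\,\Big(r^{-s}V_t+r|\nabla Q_tR_r|\Big)\dd x\,
 \frac{{\rm d}r}r\le C\|f\|_{L^p}^p.
\end{equation}
Let $D(z)=\int\omega(x)\big(|d_zu(x)|^2+\ell(x,z)\big)\dd x$, so that
$\int DK\dd z\le\int\omega f$. Since $V_t$ is a variance and
$\int\nabla q_t=0$,
\[
 \big(r^{-s}V_t+r|\nabla Q_tR_r|\big)(x)\le C\iint q_t(x-y)q_t(x-y-h)
 \big(r^{-s}|d_hu|^2+|d_hR_r|\big)(y)\dd y\dd h.
\]
By \eqref{q}, $q(y)q(y-h)\le Ce^{-|y|/4}e^{-|h|/4}$. Setting
$k_r(h)=r^{-n}e^{-|h|/(4r)}$ and using \eqref{A1}, we get
\begin{equation}\label{errors2}
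 \int\omega\big(r^{-s}V_t+r|\nabla Q_tR_r|\big)\dd x
 \le C\int k_r(h)\Big(r^{-s}D(h)+\int\omega\,|d_hR_r|\dd y\Big)\dd h.
\end{equation}

To estimate the last integral, let $\pi$ be the sum of the Dirac mass at $0$
and the Lebesgue measure on $[0,1]$. By the definition of $R_r$,
\[
 |d_hR_r(y)|\le C\int_{|z|>r}K(z)
 \int\big|d_h\big(|d_zu|^2\big)\big|(y-\theta z)\dd\pi(\theta)\dd z.
\]
With $\eta=(r/|z|)^{s/2}\le1$, Young's inequality gives
\[
 \big|d_h\big(|d_zu|^2\big)\big|\le\eta|d_zu|^2+\frac2\eta|d_zd_hu|^2
 \le\eta|d_zu|^2+\frac4\eta\big(|d_hu|^2+|d_hu(\cdot+z)|^2\big).
\]
As a function of $z$, $\eta^{-1}K\chi_{\{|z|>r\}}$ has a radially nonincreasing
majorant with integral $Cr^{-s}$. Applying \eqref{A1} to the dilations of this
majorant, we see that, for every $\lambda\in\R$,
\[
 \int\omega(y)\int_{|z|>r}\eta^{-1}K(z)\,|d_hu(y+\lambda z)|^2\dd z\dd y
 \le Cr^{-s}D(h).
\]
The choices $\lambda=-\theta$ and $\lambda=1-\theta$ yield
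\[
 \int\omega\,|d_hR_r|\dd y\le Cr^{-s}D(h)
 +C\int_{|z|>r}\Big(\frac r{|z|}\Big)^{s/2}D(z)K(z)\dd z.
\]
Insert this in \eqref{errors2} and integrate against ${\rm d}r/r$. Since
\[
 \int_0^\infty r^{-s}k_r(h)\,\frac{{\rm d}r}r\le CK(h),\qquad
 \int_0^{|z|}\Big(\frac r{|z|}\Big)^{s/2}\frac{{\rm d}r}r=\frac2s,
\]
the result is at most $C\int DK$. Now \eqref{errors} follows from
\eqref{weight}.

\smallskip
\noindent\textit{Step 5: Conclusion.}
We have
\[
 A_t\nabla f_t=\dv S_t-f_t\dv A_t,\qquad
 \dv S_t=Q_tF+\dv Q_tG+\dv Q_tR_r.
\]
Taking $w=\nabla f_t/f_t$ in \eqref{garding}, and recalling that $|w|\le C/r$,
we find
\[
 |\nabla f_t|\le C\big(f_t|\nabla A_t|+|\nabla Q_tG|\big)
 +C\big(|Q_tF|+|\nabla Q_tR_r|+r^{-1-s}V_t\big).
\]
Multiply by $f_t^{p-2}|\nabla f_t|$. Use Young's inequality on the first group
of terms, and $|\nabla f_t|\le Cf_t/r$ on the second. Since
${\rm d}t=2r\dd r$, the estimates \eqref{direction} and \eqref{errors} give
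\[
 \mathcal I(f)\le C\|f\|_{L^p}^p
 +C\int_0^1\!\!\int f_t^{p-2}|\nabla Q_tG|^2\dd x\dd t
 +C\int_0^1\!\!\int f_t^{p-1}|Q_tF|\dd x\dd r.
\]
The positive and negative parts of the entries of $G$ are at most $Cf$, and
$p<2$. By \eqref{dissipation} applied to those parts, the first integral is at
most $C(p-1)^{-1}\|G\|_{L^p}^p$. For $r\le1$ we have
$\|q_t\|_{L^p}\le Cr^{-n(p-1)/p}\le Cr^{-1/2}$, so the second integral is at
most $C\|f\|_{L^p}^{p-1}|F|(\R^n)$. Finally, $\|f_1\|_{L^p}\le C\|f\|_{L^1}$.
The upper bound in \eqref{dissipation} now gives
\[
 \|f\|_{L^p}^p\le C(p-1)\|f\|_{L^p}^p
 +C\Big(\|f\|_{L^1}^p+\|G\|_{L^p}^p+\|f\|_{L^p}^{p-1}|F|(\R^n)\Big).
\]
We fix $p$ so close to $1$ that $C(p-1)\le1/2$ and $sp<1$. Since
$\|f\|_{L^p}$ is finite, the proposition follows.
\end{proof}

From now on, when \eqref{A} holds, $p$ is the exponent of
Proposition~\ref{prop} and $\sigma=sp$.

\begin{proof}[Proof of Theorem~\ref{thm_maps}]
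Assume \eqref{A}. Proposition~\ref{prop}, applied to $u(\lambda\,\cdot)$ with
$W=0$ and $G=0$, gives
\[
 \|e_u\|_{L^p}\le C\big(\lambda^{-\vartheta}\EE(u)
 +\lambda^{1-\vartheta}\|\delta\EE(u)\|\big)\qquad\text{for all }\lambda>0.
\]
Optimizing in $\lambda$ proves \eqref{main_maps}.

Conversely, suppose that a finite convex combination
$M=\sum_j\mu_j\Sigma(\xi_j)$ satisfies $Mw=0$ for some $w\ne0$. For a real
function $\varphi\in C^\infty_c(\R^n)$, let $u_k$ be the map with complex
components $k^{-s/2}(\mu_j/m(\xi_j))^{1/2}\varphi(x)e^{ik\xi_j\cdot x}$. Then
\[
 |d_zu_k(x)|^2=k^{-s}\sum_j\frac{\mu_j}{m(\xi_j)}
 \Big(|d_z\varphi(x)|^2+2\varphi(x)\varphi(x+z)(1-\cos k\xi_j\cdot z)\Big).
\]
The first term contributes $O(k^{-s})$ to $e_{u_k}$ in $L^1$ and to $T_{u_k}$
in $W^{1,1}$. In the second, replace $z$ by $z/k$. Dominated convergence and
\eqref{fourier} show that $e_{u_k}\to2\varphi^2$ in $L^1$ and
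$T_{u_k}\to\varphi^2M$ in $W^{1,1}$. So \eqref{main_maps} would imply
\[
 \|\varphi^2\|_{L^p}\le C\|\varphi^2\|_{L^1}^{1-\vartheta}
 \|M\nabla(\varphi^2)\|_{L^1}^\vartheta.
\]
Compress $\varphi$ by a factor $\varepsilon$ in the direction $w$. The
left-hand side is multiplied by $\varepsilon^{1/p}$ and, since $Mw=0$, the
right-hand side by $\varepsilon$. Letting $\varepsilon\to0$ gives a
contradiction.
\end{proof}

For $U\subset\R^n$ we write
$\EE(u;U)=\frac12\int_U\int_U|u(x)-u(y)|^2K(x-y)\dd x\dd y$ and
$P_K(E;U)=\EE(\chi_E;U)$. We define $P_\sigma(E;U)$ in the same way.

\begin{proof}[Proof of Theorem~\ref{thm_sets}]
By Lemma~\ref{lem_symbol}(iii) we may assume \eqref{A}. Put $e=e_{\chi_E}$, and
let $x\in E$, $y\notin E$ and $\rho=|x-y|$. Each point of $B_\rho(x)$
contributes either to the integral $e(x)$ or to $e(y)$, with a kernel at least
$c\rho^{-n-s}$. Hence $e(x)+e(y)\ge c\rho^{-s}$, and so
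\[
 |x-y|^{-n-\sigma}\le C\big(e(x)^{p-1}+e(y)^{p-1}\big)K(x-y).
\]
Integrating, we obtain for all measurable $E$ and $U$
\begin{equation}\label{gain}
 P_\sigma(E;U)\le C\int_Ue^p\dd x.
\end{equation}

Suppose that $|E|>0$ and $\|\delta P_K(E)\|<\infty$. By \eqref{gain} and
Theorem~\ref{thm_maps},
\begin{equation}\label{gain2}
 P_\sigma(E)^{1/p}\le CP_K(E)^{1-\vartheta}\|\delta P_K(E)\|^\vartheta<\infty.
\end{equation}
Splitting the integral $P_K(E)$ at $|x-y|=|E|^{1/n}$, and using the fractional
isoperimetric inequality $|E|^{1-\sigma/n}\le CP_\sigma(E)$, we get
\begin{equation}\label{compare}
 P_K(E)\le C|E|^{\frac{\sigma-s}n}P_\sigma(E)+C|E|^{1-\frac sn}
 \le CP_\sigma(E)^{\frac{n-s}{n-\sigma}}.
\end{equation}
Insert this in \eqref{gain2}. Since
$\frac1p-(1-\vartheta)\frac{n-s}{n-\sigma}=\vartheta\,\frac{n-1-s}{n-\sigma}$,
we obtain the bound for the second term in \eqref{main_sets}. The bound for
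the first term then follows from \eqref{compare}.
\end{proof}

\begin{remark}\label{rem}
(a) The sets $A_N\subset B_1$ of~\cite{JP26} have $P_s(A_N)$ and
$\int|H_s^{A_N}|$ both comparable to $N^s$. Splitting the integral as above
gives $P_s(A_N)\le CP_\sigma(A_N)^{s/\sigma}$, so
$P_\sigma(A_N)\ge cN^\sigma$. Thus, for the Euclidean kernel,
\eqref{main_sets} requires $\sigma\le ns/(n-1)$.

(b) For every $s$ there are smooth kernels that violate \eqref{A}. Let $n=2$
and consider first $m=|\xi_1|^s+|\xi_2|^s$, which corresponds to $a$ being a
sum of Dirac masses. The matrix $\Sigma(1,\varepsilon)+\Sigma(\varepsilon,1)$
has diagonal entries $2-s$ and off-diagonal entries
$-s(\varepsilon^{s-1}+\varepsilon)/(1+\varepsilon^s)$. Its determinant is
negative for small $\varepsilon$. It stays negative if we mollify $a$ and add a
small constant. By Lemma~\ref{lem_symbol}(ii), the convex set $\KK$ then
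contains a singular matrix. We do not know whether \eqref{MSK}, which involves
only sets, can fail for such kernels.
\end{remark}

\medskip
\section{Regularity and compactness}\label{sec_comp}

In this section $K$ satisfies \eqref{A} and $\Omega\subset\R^n$ is open. If $u$
is bounded on $\R^n$ and $\EE(u;\Omega)<\infty$, then
$e_u\in L^1_{\rm loc}(\Omega)$ and \eqref{first} converges absolutely for
$X\in C^1_c(\Omega;\R^n)$. We call $u$ \emph{stationary} in $\Omega$ if
$\|\delta\EE(u)\|(\Omega)=0$.

We say that $u_k\to u$ \emph{strongly} in $\Omega$ if $e_{u_k-u}\to0$ in
$L^1_{\rm loc}(\Omega)$. By the Cauchy--Schwarz inequality, this implies
\[
 \EE(u_k;U)\to\EE(u;U)\quad\text{for }U\Subset\Omega,\qquad
 \delta\EE(u_k)[X]\to\delta\EE(u)[X]\quad\text{for }X\in C^1_c(\Omega;\R^n).
\]
For a measurable set $E$, we let $\partial E$ be the closed set of points $x$
such that $0<|E\cap B_r(x)|<|B_r|$ for all $r>0$.

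\begin{theorem}\label{thm_reg}
Let $E\subset\R^n$ be measurable with $P_K(E;\Omega)<\infty$.
\begin{itemize}
\item[(i)] If $B_2\subset\Omega$, then
\[
 P_\sigma(E;B_1)\le C\big(1+P_K(E;B_2)+\|\delta P_K(E)\|(B_2)\big)^{\sigma/s}.
\]
\item[(ii)] If $\chi_{E_k}\to\chi_E$ in $L^1_{\rm loc}(\R^n)$ and
$P_K(E_k;\Omega)+\|\delta P_K(E_k)\|(\Omega)$ is bounded, then
$\chi_{E_k}\to\chi_E$ strongly in $\Omega$. In particular, $E$ is stationary in
$\Omega$ if $\|\delta P_K(E_k)\|(\Omega)\to0$.
\item[(iii)] If $E$ is stationary in $\Omega$, then
\[
 P_K(E;B_r(x))\ge c\,r^{n-s}\qquad\text{whenever }x\in\partial E
 \text{ and }B_r(x)\subset\Omega.
\]
Moreover, compact subsets of $\partial E\cap\Omega$ have upper Minkowski
dimension at most $n-\sigma$, and $E\cap\Omega$ coincides almost everywhere
with an open set.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm_AC}
Let $\Phi\in C^2(\R^d;[0,\infty))$ have a finite zero set $Z$, on which
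$D^2\Phi$ is positive definite. Let $\varepsilon_k\downarrow0$, and let
$u_k:\R^n\to\R^d$ be uniformly bounded maps, of class $C^1$ in $\Omega$, that
solve
\begin{equation}\label{AC}
 2\int_{\R^n}\big(u_k(x)-u_k(y)\big)K(x-y)\dd y
 +\varepsilon_k^{-s}\nabla\Phi(u_k(x))=0,\qquad x\in\Omega.
\end{equation}
Put $W_k=\varepsilon_k^{-s}\Phi(u_k)$. Suppose that
$\EE(u_k;\Omega)+\int_\Omega W_k$ is bounded and that $u_k\to u$ in
$L^1_{\rm loc}(\R^n)$. Then $u_k\to u$ strongly in $\Omega$ and $W_k\to0$ in
$L^1_{\rm loc}(\Omega)$. The limit $u$ is stationary in $\Omega$, and $u\in Z$
almost everywhere in $\Omega$.
\end{theorem}

Inside $\Omega$, the $L^1_{\rm loc}$ convergence assumed in these theorems
always holds along a subsequence, by the energy bound. When $d=1$,
$Z=\{\pm1\}$ and the limiting exterior datum takes the values $\pm1$,
Theorem~\ref{thm_AC} says that $u=\chi_E-\chi_{\R^n\setminus E}$ for a
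stationary point $E$ of $P_K$.

Both theorems follow from a local form of Proposition~\ref{prop}.

\begin{lemma}\label{lem_local}
Let $1\le r<R\le2$ and $\rho=(R-r)/2$. Let $\zeta\in C_c^\infty(B_{r+\rho})$
satisfy $0\le\zeta\le1$, $\zeta=1$ on $B_r$ and $|\nabla\zeta|\le2/\rho$.
Suppose that $|u|\le1$ on $\R^n$, $\EE(u;B_R)<\infty$, $0\le W\in L^1(B_R)$,
and
\[
 \Big|\delta\EE(u)[X]+\int W\dv X\Big|\le\Lambda\sup|X|
 \qquad\text{for all }X\in C^1_c(B_R;\R^n).
\]
Then
\begin{equation}\label{local}
 \|e_{\zeta u}+\zeta^2W\|_{L^p}\le C\rho^{-2}
 \Big(\EE(u;B_R)+\|W\|_{L^1(B_R)}+\Lambda+\|u\|_{L^p(B_R)}\Big).
\end{equation}
In particular, when $R=2$,
\begin{equation}\label{local2}
 \|e_u+W\|_{L^p(B_1)}\le C\big(1+\EE(u;B_2)+\|W\|_{L^1(B_2)}+\Lambda\big).
\end{equation}
\end{lemma}
\begin{proof}
With a smooth radial cutoff at scale $\rho$, write $K=K^0+K^\infty$, where
$K^0$ vanishes for $|z|\ge\rho$ and $K^\infty$ vanishes for $|z|\le\rho/2$. Let
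$T^0_u$ be defined by \eqref{stress} with $K^0$ in place of $K$. Then
$\|T_u^0\|_{L^1(B_{r+\rho})}\le C\EE(u;B_R)$.

By symmetry, the contribution of $K^\infty$ to \eqref{first} is
\[
 \iint|u(x)-u(y)|^2\dv_x\big(X(x)K^\infty(x-y)\big)\dd x\dd y.
\]
When we expand the square, the term $|u(y)|^2$ integrates to zero. So this
contribution equals $\int(g\dv X+h\cdot X)$, where
$|g|+\rho|h|\le C\rho^{-s}|u|$. Testing with $\zeta^2X$, we see that
\[
 F=\dv\big(\zeta^2(T^0_u+WI+gI)\big)
\]
is a measure whose mass is bounded by the right-hand side of \eqref{local}.
Moreover,
\[
 \dv(T_{\zeta u}+\zeta^2WI)=F+\dv G,\qquad
 G=T_{\zeta u}-\zeta^2T^0_u-\zeta^2gI.
\]

Let $\psi=|u|^2\chi_{B_R}$. For $|z|\le\rho$ and $0\le\theta\le1$,
\[
 \Big||d_z(\zeta u)(y)|^2-\zeta(y+\theta z)^2|d_zu(y)|^2\Big|
 \le C\,\frac{|z|}\rho\big(\psi(y)+\psi(y+z)\big),
\]
while $|d_z(\zeta u)(y)|^2\le2(\psi(y)+\psi(y+z))$ for all $z$. By Minkowski's
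inequality and $|u|\le1$,
\[
 \|G\|_{L^1}+\|G\|_{L^p}\le C\rho^{-s}\|u\|_{L^p(B_R)},\qquad
 \EE(\zeta u)\le\EE(u;B_R)+C\rho^{-s}\|u\|_{L^p(B_R)}.
\]
Proposition~\ref{prop} now gives \eqref{local}. For \eqref{local2}, take
$r=3/2$ and note that $e_u\le e_{\zeta u}+C$ on~$B_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_reg}]
Part (i) follows from \eqref{gain} and \eqref{local2}.

\smallskip
\noindent\textit{Step 1: Compactness.}
Let $U\Subset U'\Subset\Omega$. By \eqref{local2}, scaling and covering,
$e_{\chi_{E_k}}$ is bounded in $L^p(U')$. By \eqref{gain} and Fatou's lemma,
$P_\sigma(E_k;U')$ and $P_\sigma(E;U')$ are bounded. Hence, for small $\rho$,
the part of $\int_Ue_{\chi_{E_k}-\chi_E}$ that comes from $|z|<\rho$ is
$O(\rho^{\sigma-s})$, uniformly in $k$. For fixed $\rho$, the remaining part
tends to zero by dominated convergence. This proves (ii).

\smallskip
\noindent\textit{Step 2: The density estimate.}
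Let $E$ be stationary in $B_2$, and set
\[
 Y(r)=P_K(E;B_r)+|E\cap B_r|^{1/p}.
\]
With the notation of Lemma~\ref{lem_local},
$\|e_{\zeta\chi_E}\|_{L^p}\le C\rho^{-2}Y(R)$. For $x\in E\cap B_r$,
\[
 e_{\zeta\chi_E}(x)\ge\int_{\R^n\setminus(E\cap B_R)}K(x-y)\dd y
 \ge\max\Big\{\int_{B_r\setminus E}K(x-y)\dd y,\ c\,|E\cap B_R|^{-s/n}\Big\},
\]
where the last bound follows by comparing $E\cap B_R$ with a ball centered at
$x$. The first lower bound and H\"older's inequality give
$P_K(E;B_r)\le C\rho^{-2}Y(R)^p$. The second gives
$|E\cap B_r|^{1/p}\le C\rho^{-2}Y(R)^{1+\sigma/n}$. So, if $Y(2)\le1$ and
$\beta=\min\{p-1,\sigma/n\}$,
\[
 Y(r)\le C(R-r)^{-2}Y(R)^{1+\beta}\qquad\text{for }1\le r<R\le2.
\]
Iterating along the radii $1+2^{-j}$, we find that $Y(1)=0$ whenever $Y(2)$ is
below a fixed constant.

The complement of $E$ is stationary too, and
$|E\cap B_2|\,|B_2\setminus E|\le CP_K(E;B_2)$. Therefore, if $P_K(E;B_2)$ is
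small enough, either $E\cap B_1$ or $B_1\setminus E$ is negligible, and
$0\notin\partial E$. By scaling, this is the density estimate in (iii).

\smallskip
\noindent\textit{Step 3: The dimension estimate.}
By Step~2 and H\"older's inequality,
$\int_{B_r(x)}e_{\chi_E}^p\ge cr^{n-\sigma}$ for $x\in\partial E$ and
$B_r(x)\subset\Omega$. Since $e_{\chi_E}\in L^p_{\rm loc}(\Omega)$, a family of
disjoint balls of small radius $r$, centered in a given compact subset of
$\partial E\cap\Omega$, has $O(r^{\sigma-n})$ members. This bounds the
dimension. In particular, $\partial E\cap\Omega$ is negligible. Away from
$\partial E$, the function $\chi_E$ is locally constant almost everywhere,
which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_AC}]
It suffices to argue along subsequences, so we assume that $u_k\to u$ almost
everywhere. The bound on $\int_\Omega W_k$ gives $u\in Z$ almost everywhere in
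$\Omega$.

\smallskip
\noindent\textit{Step 1: The energy does not concentrate.}
Multiply \eqref{AC} by $(X\cdot\nabla)u_k$ and integrate by parts, first with
$K$ cut off near the origin. This gives
$\delta\EE(u_k)[X]+\int W_k\dv X=0$ for all $X\in C^1_c(\Omega;\R^n)$. Apply
\eqref{local2}, after scaling and dividing $u_k$ by a constant. It shows that
$e_{u_k}+W_k$ is bounded in $L^p_{\rm loc}(\Omega)$. By Fatou's lemma,
$e_u\in L^p_{\rm loc}(\Omega)$.

Since the zeros of $\Phi$ are nondegenerate, there is $\delta>0$ such that
\begin{equation}\label{wells}
 \nabla\Phi(b+v)\cdot v\ge\Phi(b+v)\qquad\text{for }b\in Z,\ |v|\le2\delta.
\end{equation}
Fix an open set $U\Subset\Omega$, and let $v_k=u_k-u$ and
$D_k=\{x\in U:|v_k(x)|>\delta\}$. Then $|D_k|\to0$, and H\"older's inequality
gives
\begin{equation}\label{noconc}
 \int_{D_k}(e_{v_k}+W_k)\dd x\to0.
\end{equation}

\smallskip
\noindent\textit{Step 2: The energy near the wells.}
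Let $\tau(v)=\chi(|v|)v$, where $\chi:[0,\infty)\to[0,1]$ is Lipschitz, equals
$1$ on $[0,\delta]$ and vanishes on $[2\delta,\infty)$. Let
$0\le\zeta\in C_c^\infty(U)$. Testing \eqref{AC} with $\zeta\tau(v_k)$ and
using \eqref{wells}, we get
\[
 \iint d_zu_k\cdot d_z\big(\zeta\tau(v_k)\big)K(z)\dd z\dd x
 +\int_{U\setminus D_k}\zeta W_k\le0.
\]
Write
$d_z(\zeta\tau(v_k))=\zeta\,d_z(\tau(v_k))+\tau(v_k(\cdot+z))\,d_z\zeta$. In
$L^2(K(z)\dd z\dd x)$, the second term tends to zero by dominated convergence.
The first is bounded and tends to zero almost everywhere, hence weakly. Both
vanish unless $x$ or $x+z$ lies in the support of $\zeta$, and on this set
$d_zu_k$ and $d_zu$ are bounded in the same space. Therefore
\[
 \iint\zeta(x)\,d_zv_k\cdot d_z\big(\tau(v_k)\big)K(z)\dd z\dd x
 +\int_{U\setminus D_k}\zeta W_k\le o(1).
\]
If $x$ and $x+z$ both lie in $U\setminus D_k$, then
$d_z(\tau(v_k))=d_zv_k$. In all cases $|d_z(\tau(v_k))|$ is at most a fixed
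multiple of $|d_zv_k|$. The integral of $\zeta|d_zv_k|^2K$ over the pairs with
$x\in D_k$ or $x+z\in D_k$ tends to zero by \eqref{noconc}. Over the pairs with
$x+z\notin U$ it tends to zero by dominated convergence. Using \eqref{noconc}
once more, we conclude that
\[
 \int\zeta\,(e_{v_k}+W_k)\dd x\to0.
\]
Since $U$ and $\zeta$ are arbitrary, $u_k\to u$ strongly in $\Omega$ and
$W_k\to0$ in $L^1_{\rm loc}(\Omega)$. Passing to the limit in the identity
$\delta\EE(u_k)[X]+\int W_k\dv X=0$ shows that $u$ is stationary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{All72}
W. K. Allard: On the first variation of a varifold.
{\it Ann. of Math.} {\bf 95} (1972), 417--491.

\bibitem{Ber09}
G. Berck: Convexity of $L_p$-intersection bodies.
{\it Adv. Math.} {\bf 222} (2009), 920--936.

\bibitem{CCS21}
X. Cabr\'e, E. Cinti, J. Serra: Stable solutions to the fractional Allen--Cahn
equation in the nonlocal perimeter regime. arXiv:2111.06285.

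\bibitem{CCC23}
X. Cabr\'e, M. Cozzi, G. Csat\'o: A fractional Michael--Simon Sobolev
inequality on convex hypersurfaces.
{\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 40} (2023), 185--214.

\bibitem{CRS10}
L. Caffarelli, J.-M. Roquejoffre, O. Savin: Nonlocal minimal surfaces.
{\it Comm. Pure Appl. Math.} {\bf 63} (2010), 1111--1144.

\bibitem{CSV19}
E. Cinti, J. Serra, E. Valdinoci: Quantitative flatness results and
$BV$-estimates for stable nonlocal minimal surfaces.
{\it J. Differential Geom.} {\bf 112} (2019), 447--504.

\bibitem{CR80}
R. R. Coifman, R. Rochberg: Another characterization of BMO.
{\it Proc. Amer. Math. Soc.} {\bf 79} (1980), 249--254.

\bibitem{DDG18}
G. De Philippis, A. De Rosa, F. Ghiraldin: Rectifiability of varifolds with
locally bounded first variation with respect to anisotropic surface energies.
{\it Comm. Pure Appl. Math.} {\bf 71} (2018), 1123--1148.

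\bibitem{DGPR26}
G. De Philippis, L. Gennaioli, A. Pigati, F. Rindler: Scale-invariant bounds on
thin sets for measures satisfying a first-order PDE and the anisotropic
Michael--Simon inequality. arXiv:2609.34573.

\bibitem{DP26}
G. De Philippis, A. Pigati: Michael--Simon inequality for anisotropic energies
close to the area via multilinear Kakeya-type bounds. arXiv:2601.10647.

\bibitem{FT26}
B. Firester, R. Tsiamis: The anisotropic Michael--Simon inequality.
arXiv:2608.31164.

\bibitem{GR26}
L. Gennaioli, F. Rindler: Concentration phenomena and the Vanishing Mass
Conjecture. arXiv:2608.20899.

\bibitem{JP26}
V. Julin, G. Palatucci: A counterexample to the fractional Michael--Simon
inequality. arXiv:2610.27973.

\bibitem{KT26}
M. Kwa\'snicki, J. Thompson: Volumetric density estimates for nonlocal minimal
surfaces. arXiv:2605.02176.

\bibitem{Lud14}
M. Ludwig: Anisotropic fractional perimeters.
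{\it J. Differential Geom.} {\bf 96} (2014), 77--93.

\bibitem{MS73}
J. H. Michael, L. M. Simon: Sobolev and mean-value inequalities on generalized
submanifolds of $\R^n$.
{\it Comm. Pure Appl. Math.} {\bf 26} (1973), 361--379.

\bibitem{MSW19}
V. Millot, Y. Sire, K. Wang: Asymptotics for the fractional Allen--Cahn
equation and stationary nonlocal minimal surfaces.
{\it Arch. Ration. Mech. Anal.} {\bf 231} (2019), 1129--1216.

\bibitem{Nol55}
W. Noll: Die Herleitung der Grundgleichungen der Thermomechanik der Kontinua
aus der statistischen Mechanik.
{\it J. Rational Mech. Anal.} {\bf 4} (1955), 627--646.

\end{thebibliography}
\end{document}
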